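\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[inner=2.3cm,outer=2.3cm,bottom=3.2cm]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ddiv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{headthm}{Theorem}
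\renewcommand{\theheadthm}{\Alph{headthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Saturation of Newton-Okounkov semigroups and the numerical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The numerical dimension of a pseudoeffective $\RR$-divisor $D$ can be measured by the growth of $h^0(\lfloor mD\rfloor+A)$ or by the decay of $\vol(D+tA)$, where $A$ is ample. We prove that the two measurements agree on every normal projective variety over a perfect field. More precisely, if $n$ is the dimension of the variety and $A$ is sufficiently ample, then $n!\,h^0(\lfloor mD\rfloor+A)/\vol(mD+A)$ is close to $1$ uniformly in $m$.

The main step is a saturation theorem: the interior lattice points of a Newton-Okounkov body are, after a fixed shift, values of sections of the adjoint divisor. It implies that the valued semigroup of a complete big multigraded linear series contains a translate of the set of lattice points of its cone, with no hypothesis of finite generation. We also construct a line bundle $L$ for which $h^0(mL+A)$ grows like $m^{5/2}$. Thus the numerical dimensions of Nakayama differ from one another already for line bundles.
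\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how linear series grow along the boundary of the pseudoeffective cone. Let $X$ be a normal projective variety of dimension $n$, let $D$ be a pseudoeffective $\RR$-Cartier $\RR$-divisor, and let $A$ be a sufficiently ample divisor. Nakayama \cite{Nak} defined the numerical dimension of $D$ through the growth of $h^0(\lfloor mD\rfloor+A)$ as $m\to\infty$. Lehmann \cite{Leh} defined it through the decay of $\vol(D+tA)$ as $t\to0$. The equality of these and several other definitions was asserted in \cite{Leh,Eck}, but the proofs have gaps, and the following example shows that not all of the equalities hold. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$ for a constant $C>0$.

\begin{theorem}[Lesieutre \cite{Les}]
There is a pseudoeffective $\RR$-divisor $D$ on a smooth complex projective threefold such that $h^0(\lfloor mD\rfloor+A)\asymp m^{3/2}$ for every sufficiently ample $A$.
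\end{theorem}

Filip, Lesieutre and Tosatti \cite{FLT} then showed that both functions can oscillate between two different powers. So neither has a well-defined exponent in general, and what remains of the comparison between Nakayama's and Lehmann's definitions is the following question.
\begin{itemize}
\item \emph{Is it always true that $h^0(\lfloor mD\rfloor+A)\asymp m^n\vol(D+\frac1mA)$?}
\end{itemize}
This is classical when $D$ is nef. The two functions have also been compared on Calabi-Yau varieties whose birational automorphisms move the relevant divisors into finitely many nef cones \cite{Les,HS,JW,FLT}. To our knowledge, the general case was open. We answer it affirmatively, in every characteristic and with the sharp constant.

\begin{headthm}[Theorem~\ref{thm_comparison}, Corollary~\ref{cor_numdim}]\label{thmA}
Let $X$ be a normal projective variety of dimension $n$ over a perfect field, and let $D$ be a pseudoeffective $\RR$-Cartier $\RR$-divisor. There is an ample divisor $G$, depending only on $X$ and on the support of $D-\lfloor D\rfloor$, with the following property. If $0<\varepsilon<1$ and $A$ is a Cartier divisor such that $\varepsilon A-G$ is ample, then
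$$
(1-\varepsilon)^n\;\le\;\frac{n!\,h^0(\lfloor mD\rfloor+A)}{\vol(mD+A)}\;\le\;(1+\varepsilon)^n\qquad\text{for all } m\in\NN.
$$
In particular, each version of the numerical dimension defined by sections (upper or lower, integral or real) equals the corresponding version defined by volumes.
\end{headthm}

The usual asymptotic theorems apply along a ray inside the big cone. The difficulty in Theorem~\ref{thmA} is that $mD+A$ goes to infinity parallel to the boundary. We overcome it by proving a statement about Newton-Okounkov semigroups that holds for each divisor separately.

\subsection{Saturation of valued semigroups}
We work in the framework of Cid-Ruiz, Mohammadi and Monin \cite{CMM}, which extends \cite{KK,LM,Cut14}. A smooth closed point $x\in X$ of degree $\ell$, with local parameters and a monomial order, gives a $\ZZ^n$-valued valuation whose leaves have dimension $\ell$. For a divisor $D$, let $\Gamma^{(t)}(D)$ be the set of values at which the leaf of $\HH^0(D)$ has dimension at least $t$, and let $\Delta(D)$ be the Newton-Okounkov body. The key observation of \cite{CMM} is that the sets $\Gamma^{(t)}$ form ideals of the valued semigroup. They therefore span the same cone, and the volume is read off from its fibers.

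We apply this observation to the leaves of full dimension in the adjoint linear series. These form a module over the valued semigroup, and so they occur at all lattice points lying deep inside the cone. The trace of Frobenius then brings these points back to the original scale. Put $\one=(1,\ldots,1)$.

\begin{headthm}[Theorem~\ref{thm_adjoint}]\label{thmB}
Let $D$ be a Weil divisor on $X$. If $u\in\ZZ^n$ lies in the interior of $\Delta(D)$, then
$$u-\one\in\Gamma^{(\ell)}(K_X+D).$$
\end{headthm}

For toric varieties, this is one inclusion in the classical description of adjoint sections by interior lattice points \cite{Dan}. The closest general result that we know is due to K\"uronya and Lozovanu \cite{KL}: over $\CC$, a large simplex inside an infinitesimal Newton-Okounkov body forces the adjoint divisor to separate jets. The use of the trace of Frobenius to pass from asymptotic to adjoint statements follows Musta\c{t}\u{a} and Schwede \cite{MS}.

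\subsection{Multigraded linear series}
Khovanskii \cite{Kho} proved that a finitely generated semigroup contains a translate of its saturation. For an arbitrary semigroup, one only knows this after shrinking the cone \cite[Theorem 1.6]{KK}. Valued semigroups are often not finitely generated, but those of complete linear series still satisfy Khovanskii's conclusion.

\begin{headthm}[Theorem~\ref{thm_conductor}]\label{thmC}
Let $\SSS$ be the section ring of divisors $D_1,\ldots,D_s$, and assume that one of the divisors occurring in $\SSS$ is big. Let $\Gamma_\SSS$ be its valued semigroup and $\Delta(\SSS)$ its global Newton-Okounkov body. Then there is $\gamma\in\Gamma_\SSS$ such that
$$\gamma+\big(\Delta(\SSS)\cap\ZZ^{n+s}\big)\subset\Gamma_\SSS .$$
\end{headthm}

As a consequence, the discrete Okounkov bodies studied by Jin, Rubinstein and Tian \cite{JRT} have gaps only in a boundary layer of width $O(1/k)$, and they converge at the optimal rate $O(1/k)$ (Corollary~\ref{cor_gaps}).

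Theorem~\ref{thmB} also gives a fixed divisor $H$ such that, for all divisors $D$,
$$
n!\,h^0(D)\le\vol(D+nH)\qquad\text{and}\qquad \vol(D)\le n!\,h^0(K_X+D+nH).
$$
Over an algebraically closed field, $H$ can be any very ample divisor (Theorem~\ref{thm_inequalities}). The first inequality is elementary, and upper bounds of this kind appear in \cite{YZ,Chen}. The second is the heart of Theorem~\ref{thmA}. In the setting of fat points, Dinh and H\`a \cite{DH} have used Frobenius to bound a volume by values of a Hilbert function.

\subsection{The numerical dimension of line bundles}
The divisors in \cite{Les,FLT} have irrational coefficients, and as far as we know so do those in all other examples of non-integral growth. One could therefore hope that the definitions of the numerical dimension still agree for line bundles. They do not.

\begin{headthm}[Theorem~\ref{thm_example}]\label{thmD}
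There is a pseudoeffective line bundle $L$ on a smooth complex projective variety of dimension six such that $h^0(mL+A)\asymp m^{5/2}$ for every sufficiently ample $A$. In particular, Nakayama's invariants satisfy $\kappa_\sigma(L)=2$ and $\kappa_\sigma^+(L)=3$.
\end{headthm}

\subsection{Organization of the paper}
Section~\ref{sect_notation} contains the notation and the results that we quote. We prove Theorem~\ref{thmB} in Section~\ref{sect_adjoint} and Theorem~\ref{thmC} in Section~\ref{sect_multi}. Section~\ref{sect_numdim} compares sections with volumes and proves Theorem~\ref{thmA}. The line bundle of Theorem~\ref{thmD} is constructed in Section~\ref{sect_example}.

\section{Notation and preliminaries}\label{sect_notation}

We write $\NN=\{0,1,2,\ldots\}$, denote the standard basis of $\ZZ^n$ by $\ee_1,\ldots,\ee_n$, and denote Lebesgue measure on $\RR^n$ by $\Vol$. The following data are fixed in Sections~\ref{sect_notation}--\ref{sect_numdim}.

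\begin{setup}\label{setup}
Let $\kk$ be a perfect field and $X$ a normal projective variety over $\kk$ of dimension $n\ge1$. Let $x$ be a closed point of the smooth locus, $\kk'$ its residue field, and $\ell=[\kk':\kk]$. Let $z_1,\ldots,z_n$ be a regular system of parameters at $x$, so that $\widehat{\OO}_{X,x}=\kk'[[z_1,\ldots,z_n]]$. Fix a total order on $\ZZ^n$ that is compatible with addition and satisfies $\ee_i>0$ for all $i$.
\end{setup}

This order is a well-order on $\NN^n$. The \emph{value} $\nu(f)$ of a non-zero power series $f$ is its least exponent, and the \emph{leading coefficient} is the coefficient of $z^{\nu(f)}$. We obtain a valuation $\nu$ of $\kk(X)$ with value group $\ZZ^n$ and with leaves of dimension $\ell$ over $\kk$. The lexicographic order gives the flag valuations of \cite{LM}, and orders defined by rationally independent weights give the valuations constructed in \cite[\S3.2]{CMM}.

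A \emph{divisor} is a Weil divisor with integer coefficients. For a divisor $D$, let $\HH^0(D)\subset\kk(X)$ consist of $0$ and the functions $f$ with $\ddiv(f)+D\ge0$, and let $h^0(D)=\dim_\kk\HH^0(D)$. The volume of an $\RR$-divisor $D$ is
$$
\vol(D):=\limsup_{k\to\infty}\frac{n!\,h^0(\lfloor kD\rfloor)}{k^n},
$$
and $D$ is \emph{big} if $\vol(D)>0$. The volume is invariant under linear equivalence and does not decrease when an effective $\RR$-divisor is added. On $\RR$-Cartier $\RR$-divisors it is a continuous function of the numerical class, it is homogeneous of degree $n$, and it does not decrease when a pseudoeffective class is added (see \cite[\S2.2.C]{Laz} and \cite{FKL}).

Let $g$ be a local equation at $x$ of a divisor $D$. The \emph{expansion} of $f\in\HH^0(D)$ is the power series $fg$, and we speak of its value and leading coefficient as those of the section $f$. For $u\in\NN^n$, the leading coefficients of the sections of value $u$ form, together with $0$, a $\kk$-subspace $L_u(D)\subset\kk'$. Set
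$$
\Gamma^{(t)}(D):=\{u\in\NN^n\mid\dim_\kk L_u(D)\ge t\},\qquad \Gamma(D):=\Gamma^{(1)}(D).
$$
These sets depend only on the linear equivalence class of $D$. As in \cite[\S3.1]{CMM}, we have
\begin{equation}\label{eq_count}
h^0(D)=\sum_{t=1}^{\ell}\#\Gamma^{(t)}(D),
\end{equation}
and, because leading coefficients multiply,
\begin{equation}\label{eq_ideal}
\Gamma^{(t)}(D)+\Gamma(D')\subset\Gamma^{(t)}(D+D').
\end{equation}
The \emph{Newton-Okounkov body} $\Delta(D)\subset\RR^n_{\ge0}$ is the closure of $\bigcup_{m\ge1}\frac1m\Gamma(mD)$. By \eqref{eq_ideal}, it is convex and $\Delta(D)+\Delta(D')\subset\Delta(D+D')$.

\begin{lemma}\label{lem_big}
Let $D$ be a big divisor.
\begin{enumerate}
\item[(i)] For every divisor $B$ there is $m\ge1$ such that $\Gamma^{(\ell)}(B+mD)\ne\emptyset$.
\item[(ii)] The semigroup $\{(u,m)\mid m\ge1,\ u\in\Gamma(mD)\}$ generates the group $\ZZ^{n+1}$.
\end{enumerate}
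\end{lemma}

\begin{proof}
We first recall Kodaira's lemma: for every divisor $B'$ there is $m\ge1$ with $\HH^0(mD-B')\neq0$. Choose an effective Cartier divisor $P\ge D$. After enlarging $B'$ and moving it in its class, we may assume that it is an effective Cartier divisor with no component in common with $D$ or $P$. Then $\HH^0(mD)/\HH^0(mD-B')$ embeds in $\HH^0(B',\OO(mP)|_{B'})$. The latter has dimension $O(m^{n-1})$, which proves the claim.

Choose an effective divisor $H_1$ avoiding $x$ such that $\HH^0(H_1)$ contains $z_1,\ldots,z_n$ and lifts to $\OO_{X,x}$ of a basis of $\kk'$. Then $0\in\Gamma^{(\ell)}(H_1)$ and $\ee_i\in\Gamma(H_1)$ for all $i$. Part (i) follows from \eqref{eq_ideal} by taking $B'=H_1-B$. For (ii), take $B'$ with $B'\ge H_1$ and $B'\ge-D$. Then $\Gamma(mD)$ contains a translate of $\{0,\ee_1,\ldots,\ee_n\}$, and $\Gamma((m+1)D)$ is non-empty.
\end{proof}

\begin{theorem}[{\cite[Theorem 3.11]{CMM}; see also \cite{KK,LM,Cut14}}]\label{thm_volume}
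For every divisor $D$, the set $\Delta(D)$ is compact and
$$\vol(D)=n!\,\ell\,\Vol(\Delta(D)).$$
\end{theorem}

This is the cited theorem for the algebra $\bigoplus_m\HH^0(mD)$, which is of almost integral type. If $D$ is not big, its body has dimension less than $n$ or is empty. If $D$ is big, Lemma~\ref{lem_big} shows that the indices appearing in that theorem are $1$ and that the maximal dimension of a leaf is $\ell$.

\begin{theorem}[{Khovanskii \cite{Kho}; see \cite[Theorem 1.4]{KK}}]\label{thm_Kho}
Let $S\subset\ZZ^d$ be a finitely generated semigroup that generates $\ZZ^d$ as a group, and let $C$ be the convex cone that it spans. Then $\gamma+(C\cap\ZZ^d)\subset S$ for some $\gamma\in S$.
\end{theorem}

\section{Valued semigroups of adjoint linear series}\label{sect_adjoint}

This section is devoted to the following result.

\begin{theorem}\label{thm_adjoint}
Assume Setup~\ref{setup}. Let $D$ be a divisor, and let $u\in\ZZ^n$ be an interior point of $\Delta(D)$. Then $u-\one\in\Gamma^{(\ell)}(K_X+D)$.
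\end{theorem}

Fix $D$ and $u$ as in the statement. The divisor $D$ is big by Theorem~\ref{thm_volume}, and $u-\one\in\NN^n$ because $\Delta(D)\subset\RR^n_{\ge0}$. We may assume that the support of $D$ avoids $x$. We take $K_X$ to be the divisor of $dz:=dz_1\wedge\cdots\wedge dz_n$, which also avoids $x$.

The first lemma produces a full leaf in high degree, using only finitely many sections.

\begin{lemma}\label{lem_high}
There are integers $m_0,\ldots,m_r\ge1$, non-zero sections $f_j\in\HH^0(m_jD)$ for $1\le j\le r$, and sections $g_1,\ldots,g_\ell\in\HH^0(K_X+m_0D)$ with the following properties:
\begin{enumerate}
\item[(i)] The $g_i$ have a common value $w$, and their leading coefficients form a basis of $\kk'$.
\item[(ii)] For every $q\gg0$ there are $a_1,\ldots,a_r\in\NN$ such that the products
$$F_{q,i}:=g_i\,f_1^{a_1}\cdots f_r^{a_r}\qquad(1\le i\le\ell)$$
belong to $\HH^0(K_X+qD)$ and have value $qu-\one$.
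\end{enumerate}
\end{lemma}

\begin{proof}
The integer $m_0$ and the sections $g_i$ exist by Lemma~\ref{lem_big}(i). The union of the sets $\frac1m\Gamma(mD)$ is dense in $\Delta(D)$. Hence we can choose the $f_j$ so that $(u,1)$ lies in the interior of the cone $C$ spanned by the vectors $(\nu(f_j),m_j)$. After adding finitely many sections, Lemma~\ref{lem_big}(ii) lets us assume that these vectors generate $\ZZ^{n+1}$. Let $S$ be the semigroup that they generate, and take $\gamma$ as in Theorem~\ref{thm_Kho}. For $q\gg0$ we have $q(u,1)-(\one+w,m_0)-\gamma\in C$, and therefore
$$(qu-\one-w,\;q-m_0)\in S.$$
Writing this vector as $\sum_ja_j(\nu(f_j),m_j)$ gives (ii).
\end{proof}

\subsection{Positive characteristic}
We state the next lemma for a finite set of points, since the point $x$ may split after reduction modulo $p$.

\begin{lemma}\label{lem_trace}
Let $U$ be a smooth scheme of pure dimension $n$ over a perfect field of characteristic $p>0$, and let $q=p^e$. Let $Z=\Spec E\subset U$ be a finite reduced subscheme whose ideal is generated near $Z$ by $z_1,\ldots,z_n$. Let $\LL$ be a line bundle on $U$, trivialized near $Z$. Use $dz$ and this trivialization to expand sections in $E[[z_1,\ldots,z_n]]$.

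Let $u\in\one+\NN^n$ and $c\in E$. If $\omega_U\otimes\LL^q$ has a global section with expansion $c^qz^{qu-\one}+(\text{higher terms})$, then $\omega_U\otimes\LL$ has a global section with expansion $cz^{u-\one}+(\text{higher terms})$.
\end{lemma}

\begin{proof}
Let $F$ be the absolute Frobenius of $U$. The iterated Cartier operator is an $\OO_U$-linear map $F^e_*\omega_U\to\omega_U$ (see \cite[\S1.3]{BK}). Near $Z$, every function is uniquely of the form $f=\sum_a f_a^q z^a$, with $a\in\{0,\ldots,q-1\}^n$, and the operator sends $f\,dz$ to $f_{(q-1)\one}\,dz$. Tensoring with $\LL$ gives an additive map
$$\HH^0(U,\omega_U\otimes\LL^q)\longrightarrow\HH^0(U,\omega_U\otimes\LL).$$
The ring $E$ is a product of perfect fields, and on expansions this map is
$$
\sum_{a\in\NN^n}c_az^a\;\longmapsto\;\sum_{b\in\NN^n}\big(c_{qb+(q-1)\one}\big)^{1/q}z^b.
$$
The function $b\mapsto qb+(q-1)\one$ is strictly increasing for our order, and it sends $u-\one$ to $qu-\one$. So the image of the given section has the required expansion.
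\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_adjoint} in characteristic $p>0$]
Take $q=p^e$ large enough for Lemma~\ref{lem_high}. The leading coefficients of $F_{q,1},\ldots,F_{q,\ell}$ are those of $g_1,\ldots,g_\ell$, multiplied by one non-zero element of $\kk'$. So they form a basis of $\kk'$. Hence, for every non-zero $c\in\kk'$, some section of $K_X+qD$ has value $qu-\one$ and leading coefficient $c^q$.

Apply Lemma~\ref{lem_trace} to the smooth locus $U$ of $X$, with $Z=\{x\}$ and $\LL=\OO_U(D)$. Since $X$ is normal, $\HH^0(U,\omega_U\otimes\LL)=\HH^0(K_X+D)$. Therefore $c\in L_{u-\one}(K_X+D)$, and so $L_{u-\one}(K_X+D)=\kk'$.
\end{proof}

\subsection{Characteristic zero}
We reduce modulo a prime. It is essential that the $F_{q,i}$ are monomials in a fixed finite set of sections, since the model must be chosen before $q$.

\begin{proof}[Proof of Theorem~\ref{thm_adjoint} in characteristic zero]
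We use only the sections $f_j$ and $g_i$ of Lemma~\ref{lem_high}. Let $Y\to X$ be a projective resolution that is an isomorphism over the smooth locus, and let $K_Y$ be the divisor of $dz$ on $Y$. Let $D_Y$ be the strict transform of $D$ plus a large multiple of the reduced exceptional divisor. Then $f_j\in\HH^0(Y,m_jD_Y)$ and $g_i\in\HH^0(Y,K_Y+m_0D_Y)$, while $\HH^0(Y,K_Y+D_Y)\subset\HH^0(X,K_X+D)$. Thus we may assume that $X$ is smooth.

Choose a basis $\sigma_1,\ldots,\sigma_h$ of $\HH^0(K_X+D)$ such that, for each $v\in\NN^n$, the leading coefficients of the $\sigma_k$ of value $v$ form a basis of $L_v(K_X+D)$. We must show that $\ell$ of the $\sigma_k$ have value $u-\one$.

Spread everything out over a finitely generated $\ZZ$-subalgebra $R\subset\kk$. We obtain a smooth projective $R$-scheme $\mathcal X$, a line bundle $\LL$ extending $\OO(D)$, and a closed subscheme $\mathcal Z=\Spec R'$ extending $x$, where $R'$ is finite, free and \'etale over $R$. We may assume that, near $\mathcal Z$, the $z_i$ generate the ideal of $\mathcal Z$ and the trivialization of $\OO(D)$ extends to $\LL$. We may also assume that the $f_j$, $g_i$ and $\sigma_k$ extend to sections on $\mathcal X$.

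The completion of $\mathcal X$ along $\mathcal Z$ has ring of functions $R'[[z_1,\ldots,z_n]]$, and expansions commute with base change. Since $R'\subset\kk'$, each of our sections has the same expansion over $R$ as over $\kk$. After inverting a non-zero element of $R$, the following hold:
\begin{enumerate}
\item[(a)] The leading coefficients of the $f_j$ are units of $R'$.
\item[(b)] The leading coefficients of the $g_i$ form an $R$-basis of $R'$.
\item[(c)] For each $v$, the leading coefficients of the $\sigma_k$ of value $v$ are part of an $R$-basis of $R'$.
\item[(d)] For every $s\in\Spec R$, the $\sigma_k$ restrict to a basis of $\HH^0(\mathcal X_s,\omega_{\mathcal X_s}\otimes\LL_s)$.
\end{enumerate}
Conditions (a)--(c) involve finitely many elements of $R'$, and (d) follows from generic cohomology and base change.

Let $s$ be a closed point of $\Spec R$. Its residue field $\kk(s)$ is finite, say of characteristic $p$, and $E:=R'\otimes_R\kk(s)$ is reduced of dimension $\ell$ over $\kk(s)$. Take $q=p^e$ large enough for Lemma~\ref{lem_high}. By (a) and (b), the restrictions of the $F_{q,i}$ to $\mathcal X_s$ have expansions $c_iz^{qu-\one}+(\text{higher terms})$, where $c_1,\ldots,c_\ell$ is a basis of $E$. By Lemma~\ref{lem_trace}, for every non-zero $c\in E$ there is a section $\sigma$ of $\omega_{\mathcal X_s}\otimes\LL_s$ with expansion $cz^{u-\one}+(\text{higher terms})$.

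By (d), we can write $\sigma=\sum_kt_k\,\sigma_k|_{\mathcal X_s}$ with $t_k\in\kk(s)$. Let $v$ be the least value of a $\sigma_k$ with $t_k\ne0$. By (c), the terms of exponent $v$ do not cancel. Hence $v=u-\one$, and $c$ lies in the span of the reductions of the leading coefficients of the $\sigma_k$ of value $u-\one$. As $c$ is arbitrary, these reductions span $E$. So there are $\ell$ such $\sigma_k$.
\end{proof}

\begin{example}
Let $\kk$ be algebraically closed. On $\PP^n$, with affine coordinates at $x$ and $D$ of degree $d$, the body $\Delta(D)$ is the $d$-th dilate of the standard simplex. Its interior lattice points, shifted by $-\one$, are exactly the exponents of the monomials of degree at most $d-n-1$. So Theorem~\ref{thm_adjoint} accounts for all sections of $K_X+D$. On a curve of genus $g$, with $\deg D=d>0$, it accounts for the vanishing orders $0,\ldots,d-2$. The remaining $g$ orders depend on the point.
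\end{example}

\section{Multigraded linear series}\label{sect_multi}

We now pass from single divisors to the global Newton-Okounkov body.

\begin{setup}\label{setup_multi}
Assume Setup~\ref{setup}. Let $D_1,\ldots,D_s$ be divisors, and let $M$ be $\NN^s$ or $\ZZ^s$. Write $\bm D=m_1D_1+\cdots+m_sD_s$, and assume that $\bm D$ is big for some $\bm\in M$. For the section ring $\SSS=\bigoplus_{\bm\in M}\HH^0(\bm D)$, set
$$
\Gamma^{(t)}_\SSS:=\{(u,\bm)\in\ZZ^n\times M\mid u\in\Gamma^{(t)}(\bm D)\},\qquad\Gamma_\SSS:=\Gamma_\SSS^{(1)}.
$$
Let $\Delta(\SSS)\subset\RR^{n+s}$ be the closed convex cone spanned by $\Gamma_\SSS$.
\end{setup}

By \eqref{eq_ideal}, the set $\Gamma_\SSS^{(\ell)}$ is an ideal of the semigroup $\Gamma_\SSS$. The next theorem shows that this ideal is as large as it would be in the finitely generated case.

\begin{theorem}\label{thm_conductor}
Assume Setup~\ref{setup_multi}. There is $\gamma\in\Gamma_\SSS$ such that
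$$\gamma+\big(\Delta(\SSS)\cap\ZZ^{n+s}\big)\subset\Gamma_\SSS^{(\ell)}.$$
\end{theorem}

\begin{proof}
We first relate the interior of the cone to the interiors of its fibers, as in \cite[Theorem 4.7]{CMM} and \cite{LM}. A rational point in the interior of $\Delta(\SSS)$ is a non-negative rational combination of elements of $\Gamma_\SSS$, so it has a positive multiple in $\Gamma_\SSS$. Thus, if $(u,\bm)$ is an interior lattice point, then all rational points near $u$ belong to $\Delta(\bm D)$. Hence $u$ is interior to $\Delta(\bm D)$, and Theorem~\ref{thm_adjoint} gives
\begin{equation}\label{eq_interior}
u-\one\in\Gamma^{(\ell)}(K_X+\bm D).
\end{equation}

Apply Lemma~\ref{lem_big} to a big divisor occurring in $\SSS$. Part (i), with $B=D_i$, and part (ii) show that $\Gamma_\SSS$ spans $\RR^{n+s}$. So $\Delta(\SSS)$ has an interior lattice point $(u_0,\bm_0)$. Part (i), with $B=-K_X$, gives $\mathbf b\in M$ and $w\in\Gamma(\mathbf bD-K_X)$. Put
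$$\gamma:=(u_0+w-\one,\;\bm_0+\mathbf b).$$
If $(u,\bm)$ is a lattice point of $\Delta(\SSS)$, then $(u+u_0,\bm+\bm_0)$ is an interior lattice point. By \eqref{eq_interior} and \eqref{eq_ideal}, we get $\gamma+(u,\bm)\in\Gamma_\SSS^{(\ell)}$. Taking $(u,\bm)=0$ shows that $\gamma\in\Gamma_\SSS$.
\end{proof}

The theorem does not extend to arbitrary algebras of almost integral type.

\begin{example}
The monomials $z^it^m$ with $0\le i\le m-\sqrt m$ span a graded subalgebra of $\kk[t,zt]$. Its cone is $\{0\le i\le m\}$. No translate of $\{(k,k)\mid k\in\NN\}$ is contained in its valued semigroup.
\end{example}

In \cite[\S1.4]{JRT}, the set $\frac1k\Gamma(kD)$ is called the $k$-th discrete Okounkov body, and the points of $\Delta(D)\cap\frac1k\ZZ^n$ that it misses are called gaps. It is shown there that the maximum of the first coordinate converges at the rate $O(k^{-1/n})$; sharper rates for the associated thresholds were obtained in \cite{Peng}. The following result locates the gaps and controls the whole body.

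\begin{corollary}\label{cor_gaps}
Let $D$ be a big divisor. There is $C>0$ such that, for all $k\ge1$, every lattice point of $k\Delta(D)$ at distance greater than $C$ from the boundary belongs to $\Gamma^{(\ell)}(kD)$. Moreover, the Hausdorff distance between $\frac1k\Gamma(kD)$ and $\Delta(D)$ is $O(1/k)$.
\end{corollary}

\begin{proof}
Write $\Delta=\Delta(D)$, and let $\rho$ be the largest norm of a point of $\Delta$. Theorem~\ref{thm_conductor}, with $M=\NN$, gives $(w,c)\in\ZZ^n\times\NN$ such that
$$w+\big((k-c)\Delta\cap\ZZ^n\big)\subset\Gamma^{(\ell)}(kD)\qquad\text{for all }k>c.$$
Take $C\ge|w|+c\rho$ so large that the first assertion is vacuous for $k\le c$. If $u\in k\Delta$ is at distance greater than $C$ from the boundary, then
$$u-w+c\Delta\subset k\Delta=(k-c)\Delta+c\Delta.$$
The cancellation law for compact convex sets gives $u-w\in(k-c)\Delta$. This proves the first assertion.

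Choose $c'\in\NN$ such that $c'\Delta$ contains a ball of radius $C+\sqrt n$. For $v\in\Delta$ and $k>c'$, the subset $(k-c')v+c'\Delta$ of $k\Delta$ contains a lattice point at distance greater than $C$ from the boundary of $k\Delta$. This point lies in $\Gamma(kD)$ and is within $2c'\rho$ of $kv$.
\end{proof}

The rate is optimal. For a divisor of degree $d>0$ and a very general point on a complex curve of genus $g\ge1$, one has $\Gamma(kD)=\{0,\ldots,kd-g\}$ for $k\gg0$, whereas $\Delta(D)=[0,d]$.

\section{Application to the numerical dimension}\label{sect_numdim}

We begin with two inequalities in which no constant depends on the divisor.

\begin{theorem}\label{thm_inequalities}
Assume Setup~\ref{setup}, and let $H$ be an effective divisor avoiding $x$ with $z_1,\ldots,z_n\in\HH^0(H)$. Then every divisor $D$ satisfies
$$
n!\,h^0(D)\le\vol(D+nH)\qquad\text{and}\qquad\vol(D)\le n!\,h^0(K_X+D+nH).
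$$
If $\kk$ is algebraically closed, these inequalities hold for every very ample divisor $H$.
\end{theorem}

\begin{proof}
The space $\HH^0(nH)$ contains $z^a$ for all $a\in\{0,1\}^n$. So $[0,1]^n\subset\Delta(nH)$, and
\begin{equation}\label{eq_cube}
\Delta(D)+[0,1]^n\subset\Delta(D+nH).
\end{equation}
The cubes $u+[0,1]^n$ with $u\in\Gamma(D)$ have disjoint interiors and lie in $\Delta(D+nH)$. By \eqref{eq_count} and Theorem~\ref{thm_volume},
$$
h^0(D)\le\ell\cdot\#\Gamma(D)\le\ell\,\Vol(\Delta(D+nH))=\vol(D+nH)/n!.
$$

For the second inequality, let $v\in\Delta(D)$ have no integer coordinate, and let $\lfloor v\rfloor$ be its coordinatewise round-down. Then $\lfloor v\rfloor+\one\in v+(0,1)^n$, so $\lfloor v\rfloor+\one$ is interior to $\Delta(D+nH)$ by \eqref{eq_cube}. Theorem~\ref{thm_adjoint} gives $\lfloor v\rfloor\in\Gamma^{(\ell)}(K_X+D+nH)$. Thus, up to a set of measure zero, $\Delta(D)$ is covered by the cubes $u+[0,1]^n$ with $u\in\Gamma^{(\ell)}(K_X+D+nH)$. It follows that
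$$
\vol(D)/n!=\ell\,\Vol(\Delta(D))\le\ell\cdot\#\Gamma^{(\ell)}(K_X+D+nH)\le h^0(K_X+D+nH).
$$

Finally, let $\kk$ be algebraically closed and $H$ very ample. Choose a smooth point $x$ and sections $s_0,\ldots,s_n$ of $\OO(H)$ such that $s_0(x)\neq0$ and the $z_i=s_i/s_0$ are local parameters at $x$. The divisor of $s_0$ then satisfies the hypothesis.
\end{proof}

The next theorem is the main result of this section.

\begin{theorem}\label{thm_comparison}
Assume Setup~\ref{setup}, and let $N$ be a reduced divisor. There is an ample Cartier divisor $G$ with the following property. Let $D$ be a pseudoeffective $\RR$-Cartier $\RR$-divisor such that $D-\lfloor D\rfloor$ is supported on $N$. Let $0<\varepsilon<1$, and let $A$ be a Cartier divisor such that $\varepsilon A-G$ is ample. Then, for all $m\in\NN$,
$$
(1-\varepsilon)^n\vol(mD+A)\;\le\;n!\,h^0(\lfloor mD\rfloor+A)\;\le\;(1+\varepsilon)^n\vol(mD+A).
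$$
\end{theorem}

\begin{proof}
Take $H$ as in Theorem~\ref{thm_inequalities}. Choose an ample Cartier divisor $G$ such that both $G-nH$ and $G-K_X-nH-N$ are linearly equivalent to effective divisors. Since $mD-N\le\lfloor mD\rfloor\le mD$, Theorem~\ref{thm_inequalities} gives
\begin{align*}
n!\,h^0(\lfloor mD\rfloor+A)&\le\vol(\lfloor mD\rfloor+A+nH)\le\vol(mD+A+G),\\
n!\,h^0(\lfloor mD\rfloor+A)&\ge\vol(\lfloor mD\rfloor+A-K_X-nH)\ge\vol(mD+A-G).
\end{align*}
The class $P=\varepsilon mD+(\varepsilon A-G)$ is pseudoeffective, and
$$
(mD+A+G)+P=(1+\varepsilon)(mD+A),\qquad mD+A-G=(1-\varepsilon)(mD+A)+P.
$$
The result follows from the monotonicity and homogeneity of the volume.
\end{proof}

From now on, we call a Cartier divisor $A$ \emph{sufficiently ample} for $D$ if $A-2G$ is ample. For Cartier divisors $D$ one can take $N=0$, so that a single $A$ works on the whole pseudoeffective cone.

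\begin{definition}
Let $h(m)=h^0(\lfloor mD\rfloor+A)$, with $A$ sufficiently ample. Following \cite[Chapter V]{Nak} and \cite{Les}, set
\begin{gather*}
\kappa_\sigma^-(D)=\max\Big\{k\in\NN\;\Big|\;\liminf_{m\to\infty}\frac{h(m)}{m^k}>0\Big\},\qquad
\kappa_\sigma(D)=\max\Big\{k\in\NN\;\Big|\;\limsup_{m\to\infty}\frac{h(m)}{m^k}>0\Big\},\\
\kappa_\sigma^+(D)=\min\Big\{k\in\NN\;\Big|\;\limsup_{m\to\infty}\frac{h(m)}{m^k}<\infty\Big\},\\
\kappa_\sigma^{\RR,-}(D)=\liminf_{m\to\infty}\frac{\log h(m)}{\log m},\qquad
\kappa_\sigma^{\RR,+}(D)=\limsup_{m\to\infty}\frac{\log h(m)}{\log m}.
\end{gather*}
Fix an ample divisor $B$. Replacing $h(m)$ by $m^n\vol(D+\frac1mB)$, where now $m$ runs through the real numbers, defines $\kappa_{\vol}^-$, $\kappa_{\vol}$, $\kappa_{\vol}^+$, $\kappa_{\vol}^{\RR,-}$ and $\kappa_{\vol}^{\RR,+}$.
\end{definition}

The invariant $\kappa_{\vol}^-(D)$ is the one considered by Lehmann \cite{Leh}. It is the largest integer $k$ such that $\vol(D+tB)\ge ct^{n-k}$ for some $c>0$ and all small $t>0$.

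\begin{corollary}\label{cor_numdim}
Let $D$ be a pseudoeffective $\RR$-Cartier $\RR$-divisor, $A$ sufficiently ample, and $B$ ample. Then
$$
h^0(\lfloor mD\rfloor+A)\asymp t^{-n}\vol(D+tB)\qquad\text{for } m\ge1 \text{ and } \tfrac1{m+1}\le t\le\tfrac1m .
$$
In particular, $\kappa_\sigma^-=\kappa_{\vol}^-$, $\kappa_\sigma=\kappa_{\vol}$, $\kappa_\sigma^+=\kappa_{\vol}^+$ and $\kappa_\sigma^{\RR,\pm}=\kappa_{\vol}^{\RR,\pm}$.
\end{corollary}

\begin{proof}
Since $D$ is pseudoeffective, for $c\ge1$ and $t>0$ we have
$$\vol(D+tB)\le\vol(D+ctB)\le c^n\vol(D+tB).$$
Choose $c$ such that $cA-B$ and $cB-A$ are ample. The inequalities above then give $\vol(D+\frac1mA)\asymp\vol(D+tB)$ in the stated range. Now apply Theorem~\ref{thm_comparison} with $\varepsilon=1/2$.
\end{proof}

\begin{remark}
Upper invariants must be matched with upper ones, and lower with lower, because $\kappa_\sigma^{\RR,-}$ and $\kappa_\sigma^{\RR,+}$ can differ \cite{FLT}. The corollary also shows that the order of growth of $h(m)$ does not depend on the sufficiently ample divisor $A$, and depends on $D$ only through its numerical class.
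\end{remark}

Corollary~\ref{cor_numdim} reduces the count of sections to a computation of volumes. We illustrate this with eigenvectors of birational maps. The volume estimate below is Lesieutre's argument \cite{Les}. The estimate for sections now requires no information about the canonical class or the nef cones of other models.

\begin{proposition}\label{prop_pseudo}
Let $X$ be smooth, and let $\phi:X\dashrightarrow X$ be a birational map that is an isomorphism in codimension one. Let $D_\pm$ be pseudoeffective $\RR$-divisors such that $D_++D_-$ is big, $\phi^*D_+\equiv\lambda D_+$ and $\phi^*D_-\equiv\mu^{-1}D_-$, with $\lambda,\mu>1$. Put $\alpha=n\log\mu/\log(\lambda\mu)$. Then
$$
\vol(aD_++bD_-)\asymp a^\alpha b^{n-\alpha}\quad\text{for }a,b>0,
$$
and $h^0(\lfloor mD_+\rfloor+A)\asymp m^\alpha$ for $A$ sufficiently ample and $m\ge1$.
\end{proposition}

\begin{proof}
The function $\vol(aD_++bD_-)/(a^\alpha b^{n-\alpha})$ is continuous and positive. It is invariant under scaling and under $(a,b)\mapsto(\lambda a,b/\mu)$. So it is a periodic function of $\log(a/b)$, which gives the first estimate. For a suitable $c>0$, both $cA-(D_++D_-)$ and $c(D_++D_-)-A$ are pseudoeffective. Hence $\vol(mD_++A)\asymp m^\alpha$, and Theorem~\ref{thm_comparison} gives the second estimate.
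\end{proof}

\section{A line bundle of numerical dimension $5/2$}\label{sect_example}

In this section $\kk=\CC$. We construct a two-parameter family of line bundles whose plane of classes meets the pseudoeffective cone in a single irrational ray. We then turn this family into one line bundle on a projective bundle, a device due to Cutkosky \cite{Cut86}. For $a\in\RR$, write $a_+=\max\{a,0\}$.

\subsection{Two volume functions}
Let $X\subset\PP^3\times\PP^3$ be a general complete intersection of hypersurfaces of bidegrees $(1,1)$, $(1,1)$ and $(2,2)$. This is the threefold used in \cite{Les}. By \cite[\S6]{Ogu}, it is smooth, and its Picard group is freely generated by the hyperplane classes $H_1$ and $H_2$. Moreover, the covering involutions $\tau_1,\tau_2$ of the two projections are isomorphisms in codimension one, with
$$
\tau_1^*H_1=H_1,\qquad\tau_1^*H_2=6H_1-H_2,\qquad\tau_2^*H_2=H_2,\qquad\tau_2^*H_1=6H_2-H_1.
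$$
Put $P=H_1+H_2$, $Q=H_2-H_1$ and $D_\pm=P\pm\sqrt2\,Q$. The operator $\phi^*=\tau_2^*\tau_1^*$ satisfies $\phi^*D_\pm=\lambda^{\pm1}D_\pm$, where $\lambda=17+12\sqrt2$.

Applying powers of $\phi^*$ to the ample class $2P=D_++D_-$ and rescaling shows that $D_+$ and $D_-$ are pseudoeffective. If $aD_++bD_-$ were pseudoeffective with $a<0$ or $b<0$, the same argument would make $-D_+$ or $-D_-$ pseudoeffective, which is impossible. So the pseudoeffective cone is spanned by $D_+$ and $D_-$, and Proposition~\ref{prop_pseudo} yields
\begin{equation}\label{eq_volX}
\vol_X(aP+bQ)\asymp(\sqrt2\,a+b)_+^{3/2}\,(\sqrt2\,a-b)_+^{3/2}\qquad\text{for all }a,b\in\RR.
\end{equation}

Next, let $Y$ be the square of an elliptic curve. Let $F_1,F_2$ be fibers of the two projections, and let $F_3$ be the diagonal. Then $F_i^2=0$, and $F_i\cdot F_j=1$ for $i\ne j$. The classes $P'=F_3-2F_2$ and $Q'=F_1+F_2$ satisfy $P'^2=-4$, $P'\cdot Q'=0$ and $Q'^2=2$. On an abelian surface, a class is big if and only if it is ample, that is, if it has positive square and positive degree. Therefore
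\begin{equation}\label{eq_volY}
\vol_Y(aP'+bQ')=2\,(b+\sqrt2\,a)_+\,(b-\sqrt2\,a)_+\qquad\text{for all }a,b\in\RR.
\end{equation}

\subsection{The construction}
Let $Z=X\times Y$, and write $D\boxplus D'$ for the sum of the pullbacks of divisors $D$ on $X$ and $D'$ on $Y$. Define
$$
N(a,b):=(aP+bQ)\boxplus(aP'+bQ')\qquad\text{and}\qquad B:=P\boxplus Q'.
$$
The divisor $B$ is ample. By the K\"unneth formula, $\vol_Z(D\boxplus D')=\binom52\vol_X(D)\vol_Y(D')$. So \eqref{eq_volX} and \eqref{eq_volY} give, for integers $1\le t\le m\le b\le2m$,
\begin{equation}\label{eq_volZ}
\vol_Z\big(N(m,b)+tB\big)\asymp m^{5/2}\,(\sqrt2\,t-\delta)_+^{3/2}\,(t+\delta)_+,\qquad\text{where }\delta=b-\sqrt2\,m.
\end{equation}
The implied constants do not depend on $t$, $m$ or $b$.

Let $\pi:W=\PP\big(\OO_Z(N(1,1))\oplus\OO_Z(N(1,2))\big)\to Z$ be the bundle of one-dimensional quotients, and let $L=\OO_W(1)$. The variety $W$ is smooth and projective of dimension six.

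\begin{theorem}\label{thm_example}
The line bundle $L$ is pseudoeffective. For every sufficiently ample $A$ on $W$,
$$
h^0(W,mL+A)\asymp m^{5/2}\quad\text{for }m\ge1,\qquad\vol_W(L+tA)\asymp t^{7/2}\quad\text{for }0<t\le1.
$$
In particular, $\kappa_\sigma^-(L)=\kappa_\sigma(L)=2$, $\kappa_\sigma^{\RR,\pm}(L)=5/2$ and $\kappa_\sigma^+(L)=3$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm_inequalities}, there is an integer $g\ge1$ such that every divisor $N$ on $Z$ satisfies
$$\vol_Z(N-gB)\le5!\,h^0(Z,N)\le\vol_Z(N+gB).$$
Fix an integer $c>g$. For $m\ge0$ we have
\begin{equation}\label{eq_sum}
h^0(W,mL+c\,\pi^*B)=\sum_{b=m}^{2m}h^0\big(Z,N(m,b)+cB\big).
\end{equation}
Assume $m\ge c+g$. By \eqref{eq_volZ} with $t=c+g$, a term of this sum vanishes unless $-t<b-\sqrt2\,m<\sqrt2\,t$, and each remaining term is $O(m^{5/2})$. The number of remaining terms is bounded independently of $m$.

On the other hand, take $b=\lceil\sqrt2\,m\rceil$, so that $0\le\delta<1$. By \eqref{eq_volZ} with $t=c-g\ge1$, this term is at least a positive constant times $m^{5/2}$. Hence \eqref{eq_sum} is $\asymp m^{5/2}$ for $m\gg0$.

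Now choose $c>g$ such that $A_0=L+c\,\pi^*B$ is ample. For each fixed $k\ge1$, the preceding estimate, with $kc$ in place of $c$, gives
$$
h^0(W,mL+kA_0)=h^0\big(W,(m+k)L+kc\,\pi^*B\big)\asymp m^{5/2}\qquad\text{for }m\gg0.
$$
In particular, $L$ is pseudoeffective. For large $k$, the divisor $kA_0$ is sufficiently ample. Corollary~\ref{cor_numdim} now gives the estimate for the volume, and then the estimate for sections with any sufficiently ample $A$.
\end{proof}

\begin{remark}
Taking the product of $W$ with a projective space, and pulling back $L$, gives the same growth in every dimension at least six. We do not know whether a line bundle can have non-integral growth in smaller dimension, or whether $\kappa_\sigma^{\RR,-}$ and $\kappa_\sigma^{\RR,+}$ can differ for a line bundle.
\end{remark}

\end{document}
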